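\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,thm-restate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\intvl}{\mathrm{I}}
\newcommand{\Sphere}{\mathbb{S}^3}
\newcommand{\Ball}{\mathbb{B}^4}
\newcommand{\sys}{\mathbf{T}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ms}{MS}
\DeclareMathOperator{\is}{IS}

\begin{document}
\title{Seifert surfaces of large genus are unique in the 4--ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every knot $K$ in $\Sphere$ there is a number $g_0$ such that any two Seifert surfaces for $K$ of the same genus $g\geq g_0$ become smoothly isotopic, relative to $K$, when their interiors are pushed into the 4--ball. Thus a question of Livingston, whose answer is negative in general, has a positive answer for each knot in all but finitely many genera. The proof follows paths in Kakimizu's complex of incompressible Seifert surfaces.
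\end{abstract}

\section{Introduction}

The incompressible Seifert surfaces for a knot $K$ are the vertices of the Kakimizu complex $\is(K)$, and those of minimal genus span a subcomplex $\ms(K)$. There are two reasons why $\is(K)$ can be infinite. One is that a surface can be spun around an essential torus, as in the examples of Eisner \cite{Eisner}. This accounts for the last factor in Banks's formula $|\ms(K_1\#K_2)|\cong|\ms(K_1)|\times|\ms(K_2)|\times\mathbb{R}$ for non-fibred $K_1,K_2$ \cite{Banks}. The other is that a knot, even a hyperbolic one, can have incompressible Seifert surfaces of arbitrarily large genus \cite{Lyon,Parris}.

Livingston asked in 1982 whether any of this variety survives in the 4--ball: must two Seifert surfaces of the same genus for a knot become isotopic when their interiors are pushed into $\Ball$? For some knots they must.

\begin{theorem}[\cite{Livingston}, \cite{KMY}]\label{knownthm}
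Let $K$ be the unknot or an alternating knot. Then any two Seifert surfaces for $K$ of the same genus are smoothly isotopic in $\Ball$ relative to $K$.
\end{theorem}

Conway and Powell \cite{CP} proved the corresponding topological statement for knots with Alexander polynomial 1. In general the answer is no, as was shown by Hayden, Kim, Miller, Park and Sundberg \cite{HKMPS}. We prove that, for every knot, it is no in only finitely many genera.

\begin{restatable}{theorem}{mainthm}\label{mainthm}
For every knot $K$ in $\Sphere$ there is an integer $g_0$ such that any two Seifert surfaces for $K$ of the same genus $g\geq g_0$ are smoothly isotopic in $\Ball$ relative to $K$.
\end{restatable}

In particular, an incompressible Seifert surface of large genus becomes, in $\Ball$, a minimal genus surface with trivial handles attached. The number $g_0$ cannot be bounded in terms of the genus of $K$. If $J$ is a non-trivial strongly quasipositive knot then its positive Whitehead double has genus one, and the smoothly distinct Seifert surfaces given for it by Theorem 1.6 of \cite{HKMPS} have genus $2g(J)$.

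Fix a minimal genus Seifert surface $S_0$ for $K$. Call a Seifert surface \textit{standard} if it is smoothly isotopic in $\Ball$, relative to $K$, to $S_0$ with trivial handles attached.

\begin{restatable}{corollary}{finitecor}\label{finitecor}
A knot has only finitely many non-standard Seifert surfaces, of all genera together, up to smooth ambient isotopy of $\Ball$. For a hyperbolic knot the same is true up to isotopy relative to the knot.
\end{restatable}

The idea of the proof of Theorem \ref{mainthm} is to move along a path in $\is(K)$ towards $S_0$. To cross an edge one adds tubes to a surface and then removes others. We show that a surface of large genus already contains the tubes that are needed, in the form of punctured tori that can be compressed if the rest of the surface is ignored. These cannot be used in $\Sphere$, but in $\Ball$ they can be borrowed and later returned. To find them we let a sequence of surfaces converge to a measured lamination, as Li does for Heegaard surfaces in \cite{Li}, and use the fact that $\Sphere$ contains no essential lamination.

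Section \ref{defnsection} collects definitions and known results, and Section \ref{borrowsection} contains the 4--dimensional part of the argument. Sections \ref{weightsection}--\ref{liftsection} produce the punctured tori, and Section \ref{edgesection} uses them to cross an edge. The proofs of Theorem \ref{mainthm} and Corollary \ref{finitecor} are completed in Section \ref{proofsection}.

\section{Seifert surfaces in $\Sphere$ and in $\Ball$}\label{defnsection}

We work in the smooth category, and round corners without comment. By Theorem \ref{knownthm} we may assume that $K$ is non-trivial. Orient $K$, and let $E$ be its exterior.

\begin{definition}
A \textit{Seifert surface} is a compact, connected, oriented surface $S\subset\Sphere$ with $\partial S=K$. We also regard it as properly embedded in $E$. The vertices of $\is(K)$ are the isotopy classes of Seifert surfaces that are incompressible in $E$. Two vertices are adjacent if they have disjoint representatives in $E$.
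\end{definition}

\begin{theorem}[\cite{Kakimizu} Theorem A; see also \cite{CS}]\label{kakimizuthm}
An incompressible Seifert surface of genus $g$ can be joined to $S_0$ by a path in $\is(K)$ all of whose vertices have genus at most $g$.
\end{theorem}

\begin{definition}
Identify the complement of the centre of $\Ball$ with $\Sphere\times[0,\infty)$, and call the second coordinate \textit{depth}. For a Seifert surface $S$, set $\wh S=(K\times[0,1])\cup(S\times\{1\})$.

For connected oriented surfaces in $\Ball$, write $F\simeq F'$ if $F$ and $F'$ are isotopic relative to the boundary. Write $F\#j$ for the connected sum of $F$ with $j$ unknotted tori. Say that $S$ \textit{destabilises} if $\wh S\simeq\wh{S'}\#j$ for some Seifert surface $S'$ and some $j\geq1$.
\end{definition}

\begin{proposition}[\cite{Boyle}; see also \cite{BS} Lemma 3]\label{boyleprop}
Let $F\subset\Ball$ be a connected, oriented, properly embedded surface such that $\pi_1(\Ball\setminus F)$ is cyclic. Then surgery on $F$ along any embedded 1--handle that respects the orientation gives $F\#1$.
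\end{proposition}

Such a surgery on a Seifert surface, along a 1--handle in $\Sphere$, will be called \textit{tubing}. Recall that $\pi_1(\Ball\setminus\wh S)\cong\mathbb{Z}$.

\begin{lemma}\label{compressiblelemma}
A compressible Seifert surface destabilises.
\end{lemma}
\begin{proof}
Let $D$ be a compressing disc for $S$. If $\partial D$ is non-separating then $S$ is obtained from another Seifert surface by tubing, and Proposition \ref{boyleprop} applies. Otherwise $\partial D$ bounds a subsurface $F\subset S$ of genus $j\geq1$. Push $F$ to depth 2. In the ball of points of depth at least $\frac32$ we then see a pushed-in Seifert surface for the unknot $\partial D$. By Theorem \ref{knownthm} it is isotopic to a pushed-in copy of $D$ with $j$ trivial handles. Thus $\wh S\simeq\wh{S'}\#j$, where $S'=(S\setminus F)\cup D$.
\end{proof}

\section{Borrowing handles}\label{borrowsection}

The device of pushing different parts of a surface to different depths goes back at least to \cite{Livingston}. We apply it to the following subsurfaces.

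\begin{definition}
A \textit{loose handle} is a once-punctured torus $T\subset\Sphere$ for which there is a disc $D\subset\Sphere$ such that $D\cap T=\partial D$ is a non-separating curve in $\Int(T)$.

A \textit{system} of $k$ loose handles in a Seifert surface $S$ is a sequence $\sys=(T_1,\ldots,T_k)$ of disjoint loose handles in $\Int(S)$, with discs $D_1,\ldots,D_k$ as above, such that $D_i\cap T_j=\emptyset$ whenever $i<j$.
\end{definition}

The discs may cross the rest of $S$, and may cross $K$. An incompressible surface can therefore contain loose handles.

Given a system $\sys$, let $\gamma_i=\partial T_i$ and $S^{\circ}=S\setminus\bigcup_i\Int(T_i)$. Let $\Delta_i$ be the disc obtained by compressing $T_i$ along $D_i$. Define
\[
S/\sys=(K\times[0,1])\cup(S^{\circ}\times\{1\})\cup\bigcup_{i=1}^k\big((\gamma_i\times[1,i+1])\cup(\Delta_i\times\{i+1\})\big).
\]
This surface is embedded in $\Ball$, because $\Delta_i$ misses $\gamma_j$ when $i<j$.

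\begin{lemma}\label{quotientlemma}
The group $\pi_1(\Ball\setminus(S/\sys))$ is cyclic, and $\wh S\simeq(S/\sys)\#k$.
\end{lemma}
\begin{proof}
We may assume $k\geq1$. Each $\gamma_i$ bounds a disc that misses the later curves, so $\Gamma=\bigcup_i\gamma_i$ is an unlink and $\pi_1(\Sphere\setminus\Gamma)$ is free of rank $k$. Take the basepoint in $\Sphere\setminus S$. Recording the signed intersections of a loop with the disjoint surfaces $T_i$ defines a homomorphism $\rho$ from $\pi_1(\Sphere\setminus\Gamma)$ to the free group on $y_1,\ldots,y_k$. Let $m_i$ be a meridian of $\gamma_i$, joined to the basepoint by a path that misses every $T_j$. Then $\rho(m_i)=y_i$. Thus $\rho$ is onto, and is an isomorphism since free groups of finite rank are Hopfian. It follows that the $m_i$ generate $\pi_1(\Sphere\setminus\Gamma)$ and do not depend on the paths chosen.

Moving outwards from the centre of $\Ball$, the surface $S/\sys$ is built from the $k$ discs $\Delta_i$ by attaching bands. The group of its complement is therefore a quotient of that of $(\Sphere\setminus\Gamma)\times\{\frac32\}$. Take an arc in $S^{\circ}$ from $\gamma_i$ to $\gamma_j$, and slide a meridian of $S/\sys$ along it. The path to the basepoint is extended by a push-off of the arc, which lies in $\Sphere\setminus S$. Hence $m_i=m_j$ in the quotient, which is therefore cyclic.

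Replacing each $\Delta_i\times\{i+1\}$ by $T_i\times\{i+1\}$ turns $S/\sys$ into a surface isotopic to $\wh S$. Each replacement is surgery along a 1--handle, namely a thickening of $D_i$ at depth $i+1$. Now apply Proposition \ref{boyleprop} $k$ times.
\end{proof}

\begin{lemma}\label{borrowlemma}
Let $S,S'$ be Seifert surfaces, of genera $g\geq g'$, that contain the same system $\sys$ of $k$ loose handles. Suppose some surface $S^*$ can be obtained from $S$ by tubing at most $k$ times, and also from $S'$ by tubing, with all the tubes disjoint from the $T_i$. Then $\wh S\simeq\wh{S'}\#(g-g')$.
\end{lemma}
\begin{proof}
Let $m\leq k$ be the number of tubes added to $S$. Add all the tubes at depth 1. By Lemma \ref{quotientlemma} and Proposition \ref{boyleprop},
\[
(S/\sys)\#m\simeq S^*/\sys\simeq(S'/\sys)\#(m+g-g').
\]
Add $k-m$ further trivial handles to each side, and use Lemma \ref{quotientlemma} again.
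\end{proof}

\begin{lemma}\label{pocketlemma}
Let $\Pi$ be a once-punctured torus. Suppose a product $\Pi\times\intvl\subset\Int(E)$ meets a Seifert surface $S$ exactly in $\Pi\times\partial\intvl$, and lies on the positive side of $S$ at both ends. If $S$ contains a loose handle disjoint from $\Pi\times\intvl$ then $S$ destabilises.
\end{lemma}
\begin{proof}
Form $S'$ from $S$ by replacing $\Pi\times\partial\intvl$ with $\partial\Pi\times\intvl$. Then $S'$ is connected and orientable, and its genus is one less than that of $S$. Write $\Pi$ as a disc $\delta$ with two bands attached, and let $S^*$ be the result of tubing $S$ along $\delta\times\intvl$. The products of the two bands with $\intvl$ show that $S^*$ is also obtained from $S'$ by tubing twice. Apply Lemma \ref{borrowlemma} with $k=1$.
\end{proof}

\section{Bounding the weight}\label{weightsection}

We use normal surfaces, allowing triangulations that are not simplicial. The \textit{weight} of a surface is the number of points in which it meets the 1--skeleton. An essential surface in an irreducible, $\partial$--irreducible manifold can be isotoped to be normal without increasing its weight. We need the following fact, on which Haken's finiteness theorem rests.

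\begin{proposition}[\cite{JO}; \cite{Matveev} Theorem 4.1.36 and Section 6.3]\label{hakenprop}
Let $M$ be a triangulated compact orientable 3--manifold whose interior is hyperbolic of finite volume. A connected, two-sided, essential normal surface that has least weight in its isotopy class is a sum of fundamental surfaces of negative Euler characteristic.
\end{proposition}

There are finitely many fundamental surfaces, so such a surface $F$ has weight $O(|\chi(F)|)$. This extends to disconnected surfaces, as disjoint essential surfaces have disjoint least weight representatives \cite{JR1}. The estimate does not depend on the triangulation, since a normal surface of weight $w$ in one triangulation can be positioned to have weight $O(w)$ in another. When $E$ contains essential tori the estimate fails, and we must allow a diffeomorphism.

\begin{proposition}\label{weightprop}
There are a triangulation of $E$, with one vertex on $\partial E$, and a constant $C$ with the following property. For each incompressible Seifert surface $S$, of genus $g$, there is a diffeomorphism $h$ of $E$, isotopic to the identity on $\partial E$, such that $h(S)$ is normal and has weight at most $Cg$. If $K$ is hyperbolic then $h$ is isotopic to the identity.
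\end{proposition}
\begin{proof}
Remove from $E$ a product collar of each JSJ torus. Each remaining piece is hyperbolic, or is Seifert fibred over a planar orbifold of negative Euler characteristic (see \cite{Budney}). Triangulate $E$ so that the pieces are subcomplexes, each of their boundary tori has one vertex, and the two ends of each collar are triangulated in the same way. In such a torus an essential multicurve $c$ has a unique normal representative. Its weight $\ell(c)$ is a norm of the homology class given by orienting $c$ coherently.

Isotope $S$ to meet the JSJ tori minimally and to be a product in the collars. For each piece $M$, the surface $S\cap M$ is essential and has no closed components, and $|\chi(S\cap M)|<2g$. If $M$ is hyperbolic then $S\cap M$ is isotopic to a normal surface of weight $O(g)$. If $M$ is Seifert fibred we may take $S\cap M$ to be vertical or horizontal. In either case it meets a regular fibre $O(g)$ times, by the Riemann--Hurwitz formula.

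We claim that $\ell(S\cap\Theta)=O(g)$ for each boundary torus $\Theta$ of each piece. This is clear if $\Theta=\partial E$ or if there is a hyperbolic piece on one side of $\Theta$. Otherwise the fibres on the two sides have different slopes, and $S\cap\Theta$ meets each of these slopes $O(g)$ times. The claim follows.

Suppose $S\cap M$ is vertical. It then consists of $O(g)$ annuli, lying over essential arcs in the base. There are only finitely many systems of disjoint non-parallel essential arcs, up to isotopy and diffeomorphisms of the base that are the identity near the boundary and the cone points. These diffeomorphisms lift to $M$. So some diffeomorphism of $M$, isotopic to the identity on $\partial M$, takes $S\cap M$ to a normal surface of weight $O(g)$.

Suppose $S\cap M$ is horizontal. It then consists of parallel fibres of a fibration of $M$ over the circle. Orient them coherently, and let $u\in H^1(M;\mathbb{Z})$ be the dual class. Since $M\subset\Sphere$, restriction to $H^1(\partial M;\mathbb{Z})$ is injective, so $\|u\|=O(g)$. Fix closed 1--forms that represent a basis of $H^1(M;\mathbb{Z})$ and are invariant under the circle action on $M$, and let $\omega$ be the combination of them that represents $u$. The value of $\omega$ on the generator of the action is a non-zero constant. Thus $\omega$ defines a fibration $M\to\mathbb{R}/\mathbb{Z}$, whose level sets are isotopic to $S\cap M$. Their average weight is the integral of $|\omega|$ over the 1--skeleton, which is $O(g)$. So $S\cap M$ is isotopic to a normal surface of weight $O(g)$.

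We now have a diffeomorphism of each piece, and must extend these over the collars $\Theta\times\intvl$. The maps on the two ends of a collar are isotopic to the identity, and take $S\cap\Theta$ to the same normal multicurve $c$. If $c$ is empty, any extension will do. Otherwise let $m=O(g)$ be the number of its components. Up to an isotopy preserving $c$, the two maps differ by a translation that moves each component along by $j$ places, where $0\leq j<m$. We can therefore choose the extension so that the image of $S$ in the collar is obtained by cutting and pasting $c\times\intvl$ with $j$ parallel copies of $\Theta$. This has weight $O(g)$. Finally, normalise the resulting surface in $E$.
\end{proof}

We fix this triangulation and this constant from now on. Note that $h$ extends to a diffeomorphism of $\Sphere$ that fixes $K$. Note also that all normal Seifert surfaces have the same normal boundary curve, so each has a bounded number of normal discs that meet $\partial E$.

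\section{Finding handles in a measured lamination}\label{laminationsection}

A loose handle in a limit of surfaces need not be present in the surfaces themselves, because they may spiral around it. We therefore look for something stronger.

\begin{definition}\label{doubledefn}
A \textit{double handle} is a compact, connected, orientable surface $F\subset\Sphere$ with a simple closed curve $\gamma\subset\Int(F)$ such that the following hold.
\begin{itemize}
 \item[(D1)] The curve $\gamma$ bounds a disc in $\Sphere$ whose interior misses $F$.
 \item[(D2)] The curve $\gamma$ is the whole boundary of a subsurface $F'\subset F$ of positive genus.
 \item[(D3)] The surface $F\setminus F'$ contains a loose handle.
\end{itemize}
\end{definition}

\begin{lemma}\label{closedlemma}
Let $Z$ be obtained from a closed connected surface $\Sigma\subset\Sphere$ by removing finitely many disjoint discs. If $\Sigma$ has positive genus then $Z$ contains a loose handle. If $\Sigma$ has genus at least 2 then $Z$ is a double handle.
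\end{lemma}
\begin{proof}
The discs can be shrunk and moved anywhere in $\Sigma$ by an isotopy of $\Sphere$ preserving $\Sigma$, so it is enough to treat $\Sigma$ itself. Let $D$ be a compressing disc for $\Sigma$. If $\partial D$ is non-separating, a neighbourhood $T$ of the union of $\partial D$ and a dual curve is a loose handle. If it is separating, compress along $D$ and apply induction to one of the two resulting surfaces.

Now suppose the genus is at least 2. If $\partial D$ is non-separating then $\partial T$ also bounds a compressing disc, obtained by compressing $T$ along $D$ and pushing the result off $\Sigma$. So in either case there is a compressing disc with separating boundary $\gamma$. Both sides of $\gamma$ contain loose handles, by the first part.
\end{proof}

In particular, (D1) and (D2) imply that $F'$ contains a loose handle.

\begin{definition}
A \textit{normal measured lamination} is a lamination $\mu\subset\Int(E)$ that meets each tetrahedron in normal discs, together with a transverse measure that has full support and no atoms. For each disc type $\sigma$, let $x_{\sigma}$ be the total measure of the discs of that type. Set $\chi(\mu)=\sum_{\sigma}c_{\sigma}x_{\sigma}$, where $\sum_{\sigma}c_{\sigma}x_{\sigma}$ is the usual linear formula for the Euler characteristic of a normal surface.

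Choose a side of each disc type. The \textit{height} of a normal disc of $\mu$ is the measure of the discs of the same type that lie on the chosen side of it.
\end{definition}

Let $x$ be a non-zero, non-negative real solution of the matching equations that uses at most one quadrilateral type in each tetrahedron and no disc type that meets $\partial E$. Then $x$ comes from a normal measured lamination. This is built by taking a \textit{stack} $\sigma\times[0,x_{\sigma}]$ of discs of each type, gluing the stacks isometrically across the faces, and splitting open the finitely many singular leaves (see \cite{MS}, \cite{Li}).

Each height in $[0,x_{\sigma}]$ is attained by one or two discs of type $\sigma$, and all but countably many are attained by only one. By measuring along the edges of the triangulation we find a finite set $A=-A\subset\mathbb{R}$ such that the heights $s,s'$ of any two normal discs that meet satisfy
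\begin{equation}\label{heighteqn}
s'=\pm s+a\quad\textrm{for some }a\in A.
\end{equation}
Hence the number of normal discs in a ball of radius $r$ in a leaf is bounded by a polynomial in $r$. This is a special case of a theorem of Plante \cite{Plante}.

\begin{theorem}[\cite{MS} Chapter I Theorem 3.2]\label{msthm}
A measured lamination in a closed 3--manifold, other than a foliation, is a finite disjoint union of sublaminations, each of which is either a family of compact leaves or exceptional minimal.
\end{theorem}

Here \textit{exceptional minimal} means that every leaf is dense and that transversals meet the lamination in Cantor sets. All the leaves are then non-compact.

\begin{lemma}\label{genuslemma}
If $\chi(\mu)<0$ then some leaf of $\mu$ contains a once-punctured torus.
\end{lemma}
\begin{proof}
Let $\varepsilon>0$. The group generated by $A$ is free abelian of finite rank, so it contains a finite set $\Phi=-\Phi$ with $|(\Phi+a)\setminus\Phi|\leq\varepsilon|\Phi|$ for all $a\in A$. For $t\in\mathbb{R}$, consider the finitely many normal discs whose heights lie in $(t+\Phi)\cup(-t+\Phi)$. Let $F_t$ be a regular neighbourhood of their union in the leaves. Let $n_{\sigma}(t)$ be the number of these discs that have type $\sigma$, and let $e(t)$ be the number that meet a disc not in the collection. Then
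\[
\int_{\mathbb{R}}n_{\sigma}(t)\,dt=2|\Phi|x_{\sigma}\qquad\textrm{and}\qquad\int_{\mathbb{R}}e(t)\,dt=O(\varepsilon|\Phi|),
\]
the second by (\ref{heighteqn}). We have $\chi(F_t)=\sum_{\sigma}c_{\sigma}n_{\sigma}(t)+O(e(t))$, and the number $|\partial F_t|$ of boundary circles is $O(e(t))$. Therefore
\[
\int_{\mathbb{R}}\big(\chi(F_t)+|\partial F_t|\big)\,dt=|\Phi|\big(2\chi(\mu)+O(\varepsilon)\big),
\]
which is negative when $\varepsilon$ is small. So some component of some $F_t$ still has negative Euler characteristic after its boundary is capped off with discs. That component contains a once-punctured torus.
\end{proof}

Until the end of Lemma \ref{treelemma}, let $\mu$ be exceptional minimal with $\chi(\mu)<0$. Fix a line field transverse to $\mu$. Let $Y$ be a compact, connected, orientable subsurface of a leaf. Its holonomy preserves the measure and the transverse orientation, and so is trivial. On at least one side of $Y$ the line field therefore gives arbitrarily thin products $Y\times[0,1]$, with $Y\times\{0\}=Y$, that meet $\mu$ in $Y\times X$ for a Cantor set $X\subset[0,1)$ containing $0$. We call the surfaces $Y\times\{c\}$, for $c\in X$, \textit{copies} of $Y$. Every leaf contains one with $c>0$. By compactness of $\mu$ we obtain the following.
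\begin{itemize}
 \item[($*$)] For each such product there is an $r$ such that every ball of radius $r$ in every leaf contains one of the copies $Y\times\{c\}$.
\end{itemize}
In particular, every leaf contains a once-punctured torus.

A lamination is \textit{essential} if no leaf is a sphere or a torus bounding a solid torus, and each completed complementary region is irreducible with incompressible and end-incompressible boundary. The last condition means that the boundary of any properly embedded half-plane in the region also bounds a half-plane in the boundary of the region.

\begin{theorem}[\cite{GO} Theorem 1]\label{gothm}
The leaves of an essential lamination in a closed orientable 3--manifold are $\pi_1$--injective.
\end{theorem}

\begin{lemma}\label{disclemma}
There is a disc $D\subset\Sphere$ such that $D\cap\mu=\partial D$ and $\partial D$ does not bound a disc in its leaf.
\end{lemma}
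\begin{proof}
Suppose not. No leaf is a sphere or a torus. Let $V$ be a completed complementary region of $\mu$ in $\Sphere$. It is irreducible because $\mu$ is connected, and $\partial V$ is incompressible by assumption. We show that $\partial V$ is end-incompressible, by the usual treatment of monogons (compare \cite{FO}). Then $\mu$ is essential in $\Sphere$, which contradicts Theorem \ref{gothm} since its leaves are not simply connected.

The horizontal boundary of an $\intvl$--bundle is end-incompressible, so we may assume $V$ is not an $\intvl$--bundle with horizontal boundary $\partial V$. Write $V=G\cup P$, where $G$ is compact and connected, $P$ is an $\intvl$--bundle with horizontal boundary $P\cap\partial V$, and $G\cap P$ is the vertical boundary of $P$ and consists of finitely many annuli. By enlarging $G$ we may assume that every component of $P$ is non-compact.

The annuli are incompressible. Otherwise the two boundary curves of one of them bound discs in $\partial V$. These discs are compact, so they lie in $G$. Irreducibility then shows that $G$ is a ball meeting $P$ in a single annulus, and $V$ is an $\intvl$--bundle.

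The annuli are also $\partial$--incompressible. Otherwise one of them is parallel into $\partial V$. The solid torus it cuts off is compact, and so equals $G$. Then the base $B$ of $P$ is connected with one boundary circle, and $V$ is homeomorphic to $P$, with $\partial V$ corresponding to the whole of $\partial P$. The vertical disc over any essential arc in $B$ would compress $\partial V$. So $B$ is a half-open annulus and $\partial V$ is an annulus. This is impossible, since every leaf contains a once-punctured torus.

By innermost circle and outermost arc arguments, any properly embedded half-plane in $V$ can now be isotoped off the annuli. It then lies in the $\intvl$--bundle $P$, and so its boundary bounds a half-plane in $\partial V$.
\end{proof}

Let $\alpha=\partial D$, and let $L$ be the leaf containing $\alpha$. There is a complementary region on one side of $L$, and $\mu$ accumulates on the other. Hence $L$ is two-sided, and so orientable.

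\begin{lemma}\label{treelemma}
Let $\Pi$ be a once-punctured torus in a leaf of $\mu$. Then $L$ contains a compact connected surface $F$, with a curve $\gamma$ satisfying \textup{(D1)} and \textup{(D2)}, such that $F\setminus F'$ contains either a loose handle or a copy of $\Pi$.
\end{lemma}
\begin{proof}
By ($*$), every unbounded component of $L\setminus\alpha$ contains infinitely many disjoint copies of $\Pi$. If $\alpha$ bounds a compact subsurface of $L$ then this has positive genus, and we may take $\gamma=\alpha$. Otherwise choose a compact connected $Y\subset L$, with $\alpha$ in its interior, such that each component of $Y\setminus\alpha$ contains two disjoint copies of $\Pi$. Take a product $Y\times[0,1]$ as above. It lies on the opposite side of $L$ from $D$, and we choose it thin enough to miss $\Int(D)$.

For $c\in X$, the curve $\alpha_c=\alpha\times\{c\}$ bounds the disc $D_c=D\cup(\alpha\times[0,c])$. Let $\mathcal{A}$ be the family of those $\alpha_c$ that lie in $L$. It is locally finite in $L$, and cuts $L$ into \textit{parts}. Each part contains a component of $(Y\setminus\alpha)\times\{c\}$ for some $c$, and so contains two disjoint copies of $\Pi$.

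Case 1: Some curve of $\mathcal{A}$ does not separate $L$. An embedded cycle in the dual graph of $\mathcal{A}$ gives a simple closed curve $\beta\subset L$ that crosses at least one curve of $\mathcal{A}$, and crosses none more than once. Let $c$ be least such that $\beta$ crosses $\alpha_c$. Take a copy $\Pi'$ of $\Pi$ in a part adjacent to $\alpha_c$. We may choose $\beta$ to miss $\Pi'$, and join $\beta$ to $\Pi'$ by an arc in that part. Let $F$ be a thin neighbourhood in $L$ of the union of $\alpha_c$, $\beta$, $\Pi'$ and this arc. By the choice of $c$ we have $D_c\cap F=\alpha_c$. Let $F'$ be a smaller neighbourhood of $\alpha_c\cup\beta$. Compressing $F'$ along $D_c$ and pushing the result off $F$ gives the disc required in (D1).

Case 2: Every curve of $\mathcal{A}$ separates $L$, and some part $Z$ has at most two boundary curves. By ($*$), every point of $Z$ is within a bounded distance of $\partial Z$, so $Z$ is compact. Its genus is at least 2, and it meets $D\cup(\alpha\times[0,1])$ only in $\partial Z$. If $\partial Z=\alpha_c$ then $Z\cup D_c$ is an embedded closed surface. Suppose $\partial Z=\alpha_c\cup\alpha_{c'}$ with $c<c'$. Near $\alpha_c$, the surface $Z$ lies on just one side of $D_{c'}$. Push the interior of $D_{c'}$ slightly to the other side, making it disjoint from $Z\cup D_c$. Again $Z$ is capped off to an embedded closed surface. By Lemma \ref{closedlemma}, $Z$ is a double handle.

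Case 3: Every curve of $\mathcal{A}$ separates $L$, and every part has at least three boundary curves. We show that this cannot happen. The dual graph is a tree in which every valence is at least 3, so both sides of each curve of $\mathcal{A}$ are unbounded. Define a \textit{triad} to be the union of three curves of $\mathcal{A}$ and a tripod in $L$ that joins them and meets them only at its ends. There is a triad, and its nearby copies in $L$ are again triads. By ($*$) there is an $r$ such that every ball of radius $r$ in $L$ contains a triad.

Let $U$ be one side of a curve of $\mathcal{A}$. Choose a point of $U$ at distance $r+1$ from $\partial U$, and a triad within distance $r$ of it. Each curve of the triad has a side that misses the tripod. These three sides are disjoint, so at least two of them do not contain $\partial U$, and those two lie in $U$. Repeat the construction in each of the two. The curves of $\mathcal{A}$ have bounded length, so after $n$ steps we have $2^n$ distinct curves of $\mathcal{A}$ in a ball of radius $O(n)$. Each normal disc meets a bounded number of these curves. This contradicts the polynomial growth of $L$.
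\end{proof}

\begin{proposition}\label{laminationprop}
Let $\lambda$ be a normal measured lamination with $\chi(\lambda)<0$. Then some leaf of $\lambda$ contains a double handle.
\end{proposition}
\begin{proof}
One of the sublaminations $\mu$ given by Theorem \ref{msthm} has $\chi(\mu)<0$. If its leaves are compact then one of them has genus at least 2, and Lemma \ref{closedlemma} applies. Otherwise apply Lemma \ref{treelemma} to the once-punctured torus given by Lemma \ref{genuslemma}. The resulting subsurface $F'$ contains a loose handle. Apply Lemma \ref{treelemma} again, taking $\Pi$ to be this loose handle. A copy of a loose handle is a loose handle, so this time $F$ is a double handle.
\end{proof}

\section{Lifting the handles}\label{liftsection}

\begin{definition}
A normal surface cuts the tetrahedra into \textit{cells}. A cell is \textit{thin} if it lies between two adjacent normal discs of the same type and misses $\partial E$. Otherwise it is \textit{thick}. The thin cells have compatible $\intvl$--bundle structures.

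If $T$ is a subsurface of a normal Seifert surface that meets no thick cell, write $P(T)$ for the union of the $\intvl$--fibres that leave $T$ on its positive side.
\end{definition}

\begin{proposition}\label{liftprop}
For each $k$ there is a number $g_1(k)$ as follows. Let $S$ be a normal Seifert surface of genus $g\geq g_1(k)$ and weight at most $Cg$. Then $S$ contains a system $(T_1,\ldots,T_k)$ of loose handles with these properties.
\begin{itemize}
 \item No $T_i$ meets a thick cell, and the sets $P(T_i)$ are disjoint.
 \item If the fibres of $P(T_i)$ also end on the positive side of $S$, then $P(T_i)$ is an embedded product $T_i\times\intvl$.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose $S_1,S_2,\ldots$ are counterexamples whose genera tend to infinity. Let $x_n$ be the normal coordinate vector of $S_n$, and let $W_n$ be the number of its normal discs. Then $W_n\to\infty$. Pass to a subsequence along which $x_n/W_n$ converges to a vector $x$. This uses no disc type that meets $\partial E$, and so defines a normal measured lamination $\lambda$. The bound on the weight gives $\chi(\lambda)=\lim\chi(S_n)/W_n<0$.

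By Proposition \ref{laminationprop}, a leaf of $\lambda$ contains a double handle $F$. There are uncountably many leaves that contain parallel copies of $F$. Only finitely many leaves come from splitting, and by (\ref{heighteqn}) only countably many are one-sided. We may therefore assume that the leaf containing $F$ is of neither kind. Let $F^+$ be a finite union of its normal discs that contains $F$ in its interior. For some $\eta>0$, the glued stacks for $x$ contain a product $F^+\times[-2\eta,2\eta]$, in which the second coordinate is a signed difference of heights.

We first describe the corresponding part of $S_n$. Number its discs of each type consecutively, and interpolate to get a real coordinate on the stack that they span. After division by $W_n$, these stacks and their gluing maps converge to those for $x$. For a disc $d$ of $F^+$ of height $s_d$, let $t_d$ be the coordinate on the corresponding stack for $S_n$, measured from $W_ns_d$ in the direction given by the co-orientation of $F^+$. Where two discs $d,d'$ of $F^+$ meet, the gluing map has the form $t_{d'}=t_d+a_n(d,d')$ with $a_n(d,d')=o(W_n)$. A partition of unity on $F^+$ now gives a single coordinate $t$ that differs from each $t_d$ by a function on $d$ of size $o(W_n)$.

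Set $J_n=[-\eta W_n,\eta W_n]$. For large $n$ we obtain an embedded product $F\times J_n\subset E$ that misses the thick cells, and a map $f_n\colon F\to\mathbb{R}/\mathbb{Z}$, such that
\[
S_n\cap(F\times J_n)=\{(z,t):t\equiv f_n(z)\bmod 1\}.
\]
Along any fixed path in $F$, a real lift of $f_n$ varies by $o(W_n)$. The vertical segments between consecutive sheets are $\intvl$--fibres of thin cells. The surface $F\times\{0\}$ is built from pieces of the same types as $F$, in the same order, so it is ambient isotopic to $F$. Thus $F\times J_n$ is a product neighbourhood of a double handle.

Fix a loose handle on each side of $\gamma$ in $F$.

Case 1: The map $f_n$ is null-homotopic on one of these two loose handles, say $T$. Then $S_n$ contains the graphs over $T$ of the functions $\tilde f_n+j$, where $\tilde f_n$ is a real lift of size $o(W_n)$ and $j$ is any integer with $|j|\leq\eta W_n/2$. Choose $k$ of these graphs, with the values of $j$ at least 3 apart. We may assume that the disc for $T$ meets $T\times J_n$ in a vertical annulus running to one end of the product. Number the graphs $T_1,\ldots,T_k$ starting from that end. Extending or shortening the annulus so that it ends on $T_i$ gives a disc $D_i$ that misses the later graphs. So we have a system.

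Case 2: The map $f_n$ is essential on both loose handles. By (D2) the curve $\gamma$ is null-homologous in $F$. After changing $t$ by a function of size $o(W_n)$, and shortening $J_n$ slightly, we may therefore assume that $f_n=0$ on $\gamma$. Then $S_n$ meets $\gamma\times J_n$ in the circles $\gamma_j=\gamma\times\{j\}$ for integers $j$. By (D1), after reversing $t$ if necessary, $\gamma_j$ bounds a disc $D(j)$ that meets $F\times J_n$ exactly in the part of $\gamma\times J_n$ where $t\leq j$.

Fix two simple closed curves forming a homology basis of each loose handle, and turn each into an arc with both ends on $\gamma$ by banding it to $\gamma$. Among these four arcs there are two, $a$ and $b$, on opposite sides of $\gamma$, along which a lift of $f_n$ changes by non-zero integers $p$ and $q$. Orient the arcs so that $p,q>0$, and note that $p,q=o(W_n)$. They lift to arcs in $S_n$, namely $a_j$ from $\gamma_j$ to $\gamma_{j+p}$ and $b_j$ from $\gamma_j$ to $\gamma_{j+q}$. For $|j|\leq\eta W_n/2$, set
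\[
G_j=\gamma_j\cup\gamma_{j+p}\cup\gamma_{j+q}\cup\gamma_{j+p+q}\cup a_j\cup b_{j+p}\cup a_{j+q}\cup b_j.
\]
The arcs $a_j$ and $b_j$ leave $\gamma_j$ on opposite sides, and $G_j\setminus\gamma_j$ is connected. So $\gamma_j$ does not separate a thin neighbourhood of $G_j$ in $S_n$. The other circles lie above $\gamma_j$, so this neighbourhood meets $D(j)$ only in $\gamma_j$. It therefore contains a loose handle with disc $D(j)$, on which $t=j+o(W_n)$.

Choose $j_1<\cdots<j_k$ in the allowed range, at least $\eta W_n/2k$ apart, and let $T_1,\ldots,T_k$ be the resulting loose handles. For large $n$ they lie in disjoint slabs of $F\times J_n$, more than 2 apart, and $D(j_i)$ misses the higher slabs. Again we have a system.

In both cases $P(T_i)$ is swept out by translating $T_i$ vertically through a distance 1, so the first property holds. The positive normal to $S_n$ points in the same vertical direction, say upwards, at every point of $T_i$. If the fibres end on the positive side of $S_n$ then it points downwards at every point of the translate. The translate is then disjoint from $T_i$, which gives the second property. So $S_n$ is not a counterexample when $n$ is large.
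\end{proof}

\section{Crossing an edge of $\is(K)$}\label{edgesection}

Let $S,S'$ be disjoint normal Seifert surfaces. They cut $E$ into two pieces; let $M$ be the one on the positive side of $S$. Consider the cells determined by $S\cup S'$. Let $N$ be a thin regular neighbourhood in $M$ of the thick cells of $M$. The closure $P$ of $M\setminus N$ is an $\intvl$--bundle, a version of the parallelity bundle of \cite{Lackenby}. Its vertical boundary is $N\cap P$, and each of its components meets $N$ because $S$ and $S'$ are connected.

The number of thick cells, and of cells that meet them, is bounded independently of $S$ and $S'$. Hence there are only finitely many possibilities for $(N;N\cap S,N\cap S',N\cap P)$ up to homeomorphism. Let $m_0$ be an upper bound for the number of annuli in $N\cap P$.

\begin{definition}
A component of $P$ is an \textit{$S$--pocket} if its horizontal boundary lies in $S$, and an \textit{$S'$--pocket} if its horizontal boundary lies in $S'$. The other components are products running from $S$ to $S'$; denote their union by $P_{\times}$. Let $B_S$, $B_{S'}$ and $B_{\times}$ be the unions of the base surfaces of the components of these three kinds.
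\end{definition}

\begin{lemma}\label{tubeslemma}
For each $m$ there is a number $k(m)$ as follows. Suppose $\chi(B_S)\geq-m$ and $g(S')\leq g(S)+m$. Let $S''$ be the surface obtained by pushing $S'$ across $P_{\times}$, so that it contains $S\cap P_{\times}$. Then some surface can be obtained from $S$ by tubing at most $k(m)$ times, and also from $S''$ by tubing, with all the tubes disjoint from $S\cap P_{\times}$.
\end{lemma}
\begin{proof}
We have
\begin{align*}
\chi(S)&=\chi(N\cap S)+\chi(B_{\times})+2\chi(B_S),\\
\chi(S')&=\chi(N\cap S')+\chi(B_{\times})+2\chi(B_{S'}).
\end{align*}
So $\chi(B_{S'})$ is also bounded below in terms of $m$. The surface $B_S\cup B_{S'}$ has at most $m_0$ boundary circles and no closed components, and therefore has one of finitely many topological types.

Let $M_1$ be the union of $N$ and all the pockets. Then $(M_1;M_1\cap S,M_1\cap S'')$ has one of finitely many types. The surfaces $S$ and $S''$ agree outside $M_1$. After collapsing the annulus $M\cap\partial E$, we can regard $M_1$ as a cobordism, relative to the boundary, from $M_1\cap S$ to $M_1\cap S''$. Each component of $M_1$ meets both ends, so the cobordism can be built from 1--handles followed by 2--handles. Let $k(m)$ be the largest number of 1--handles needed for any of the finitely many types. The level between the 1--handles and the 2--handles gives the required surface.
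\end{proof}

If $S$ is normal and $S'$ is a disjoint incompressible Seifert surface, then $S'$ can be made normal while staying disjoint from $S$, since $S$ is a barrier to normalisation (\cite{JR2} Section 3). The discussion above therefore applies to every edge of $\is(K)$ at $S$.

\begin{proposition}\label{edgeprop}
There is a number $g_2$ as follows. Let $S,S'$ be disjoint incompressible Seifert surfaces with $g(S)\geq g_2$ and $g(S')\leq g(S)$. Then either $S$ destabilises or $\wh S\simeq\wh{S'}$.
\end{proposition}
\begin{proof}
Set $k=\max\{2,k(m_0)\}$ and $g_2=g_1(k)$. We will verify the hypotheses of either Lemma \ref{borrowlemma} or Lemma \ref{pocketlemma}. These hypotheses are preserved by diffeomorphisms of $\Sphere$ that fix $K$. By Proposition \ref{weightprop} we may therefore assume that $S$ is normal with weight at most $Cg(S)$, and then that $S'$ is normal.

Let $(T_1,\ldots,T_k)$ be the system given by Proposition \ref{liftprop}. Each thick cell for $S\cup S'$ lies in a thick cell for $S$. So, if $N$ is thin enough, each $T_i$ lies in the horizontal boundary of a component of $P$.

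Case 1: Some $T_i$ lies on an $S$--pocket. Then $P(T_i)$ is contained in this pocket, so its fibres end on the positive side of $S$ and it is an embedded product. It is disjoint from the other loose handles. By Lemma \ref{pocketlemma}, $S$ destabilises.

Case 2: Every $T_i$ lies on $P_{\times}$, and $B_S$ contains a once-punctured torus $\Pi$. Since $\Pi$ and $M$ are orientable, the part of $P$ over $\Pi$ is a product. It is disjoint from $T_1$, so again $S$ destabilises.

Case 3: Every $T_i$ lies on $P_{\times}$, and $B_S$ contains no once-punctured torus. Then each component of $B_S$ is a sphere, projective plane or Klein bottle with discs removed, so $\chi(B_S)\geq-m_0$. The surface $S''$ of Lemma \ref{tubeslemma} is isotopic to $S'$ and contains every $T_i$. By Lemmas \ref{tubeslemma} and \ref{borrowlemma}, $\wh S\simeq\wh{S'}\#(g(S)-g(S'))$.
\end{proof}

\section{Completing and interpreting the proof}\label{proofsection}

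\begin{proposition}\label{destabiliseprop}
Every Seifert surface of genus at least $g_3=\max\{g_2,g(K)+1\}$ destabilises.
\end{proposition}
\begin{proof}
Suppose $S$ has genus $g\geq g_3$ and does not destabilise. By Lemma \ref{compressiblelemma} it is incompressible. Take the path from $S$ to $S_0$ given by Theorem \ref{kakimizuthm}. By Proposition \ref{edgeprop}, the second vertex $S'$ satisfies $\wh{S'}\simeq\wh S$. So $S'$ also has genus $g$ and does not destabilise. Continuing along the path, we find that $S_0$ has genus $g$, which is false.
\end{proof}

\mainthm*
\begin{proof}
First consider an edge of $\is(K)$ whose vertices $S,S'$ both have genus less than $g_3$. After applying a diffeomorphism as in Proposition \ref{weightprop}, we may take both surfaces to be normal, with $S$ of weight at most $Cg_3$. Then $\chi(B_S)$ is bounded below by a constant. By Lemma \ref{tubeslemma} there is a number $k'$, independent of the edge, such that $S$ and $S'$ become isotopic after tubing $S$ at most $k'$ times and tubing $S'$ some number of times. This conclusion is not affected by undoing the diffeomorphism.

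Set $g_0=g_3+k'$. By Proposition \ref{boyleprop}, for every $g\geq g_0$ and every such edge,
\[
\wh S\#(g-g(S))\simeq\wh{S'}\#(g-g(S')).
\]
Theorem \ref{kakimizuthm} now shows that $\wh S\#(g-g(S))\simeq\wh{S_0}\#(g-g(K))$ for every incompressible Seifert surface $S$ of genus less than $g_3$.

Let $R$ be any Seifert surface of genus $g\geq g_0$. Applying Proposition \ref{destabiliseprop} and Lemma \ref{compressiblelemma} repeatedly, we find an incompressible $S$ of genus less than $g_3$ with $\wh R\simeq\wh S\#(g-g(S))$. Hence $\wh R\simeq\wh{S_0}\#(g-g(K))$, and the right-hand side depends only on $g$.
\end{proof}

\finitecor*
\begin{proof}
A non-standard surface $R$ has genus less than $g_0$. By Lemma \ref{compressiblelemma}, $\wh R\simeq\wh S\#j$ for an incompressible $S$ with $g(S)+j<g_0$. There are finitely many normal surfaces of weight at most $Cg_0$. So, by Proposition \ref{weightprop}, there are finitely many choices of $S$ up to orientation-preserving diffeomorphisms of $\Sphere$. Such a diffeomorphism is isotopic to the identity \cite{Cerf}, and the isotopy extends over $\Ball$ so as to carry the pushed-in surface with it. If $K$ is hyperbolic then there are finitely many choices of $S$ up to isotopy in $E$, and so up to isotopy relative to $K$.
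\end{proof}

\begin{remark}
Propositions \ref{weightprop} and \ref{liftprop} have a purely 3--dimensional consequence. For a fixed knot, every incompressible Seifert surface of large enough genus contains a once-punctured torus whose boundary is unknotted. A disc bounded by that curve must cross the knot.
\end{remark}

\begin{remark}
The number $g_1(k)$ comes from a compactness argument, so the proof gives no estimate for $g_0$. We also do not decide whether the second statement of Corollary \ref{finitecor} holds for satellite knots. By Theorem 1.4 of \cite{HKMPS}, a link can bound infinitely many connected Seifert surfaces of one genus that are distinct in $\Ball$ relative to the boundary. Theorem \ref{mainthm} shows that for a knot this could happen in only finitely many genera.
\end{remark}

\end{document}
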